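\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\bP}{\mathbf P}
\newcommand{\g}{\mathfrak g}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{On elliptic conjugacy classes in Hecke double cosets}
\author{Claude}
\date{Autonomous unpublished manuscript}

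\begin{document}

\begin{abstract}
The regular elliptic part of the trace formula for a large Hecke operator is
expected to have the trace of the trivial representation as its main term. We
prove this for every arithmetic subgroup of every semisimple group over $\Q$,
with an error term controlled by the spectral gap of the operator. For test
functions with regular support, the error is at most the norm of the operator
on functions of mean zero, times a power of a logarithm. Translating conjugacy
classes of integral matrices into ideal classes, we obtain an asymptotic
analogue in every degree of the Kronecker--Hurwitz class number relation, with
an explicit constant and a power saving.
\end{abstract}

\maketitle

\section{Introduction}

In what follows, $n\ge2$ and $m\ge1$ are integers, and $\mathcal P_m$ is the
set of irreducible polynomials
\[
P=t^n-a_1t^{n-1}+\dots+(-1)^na_n\in\Z[t]\qquad\text{with } a_n=m.
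\]
For such a $P$, let $(r_1,r_2)$ be the signature of the field $\Q[t]/(P)$. Put
\begin{equation}\label{eq:rho}
H(P)=\sum_{[\mathfrak a]}\frac{R(\mathfrak a)}{w(\mathfrak a)},\qquad
\rho(P)=\frac{2^{r_1}(2\pi)^{r_2}H(P)}{|\disc P|^{1/2}}.
\end{equation}
Here $[\mathfrak a]$ runs over the classes of nonzero fractional ideals of
$\Z[t]/(P)$, invertible or not, and $R(\mathfrak a)$ and $w(\mathfrak a)$ are
the regulator and the number of roots of unity of the order
$(\mathfrak a:\mathfrak a)$. When $\Z[t]/(P)$ is maximal, $\rho(P)$ is the
residue of the Dedekind zeta function.

We wish to evaluate sums of these class numbers over $\mathcal P_m$, together
with their analogues for other algebraic groups. If $n=2$ and $\disc P<0$,
then $2H(P)$ is a Hurwitz class number, and the Kronecker--Hurwitz relation
evaluates the sum with main term $2\sum_{e\mid m}e$. In general such sums form
the regular elliptic part of the trace formula for a Hecke operator. Langlands
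\cite{L} raised the problem of finding the contribution of the trivial
representation inside this part. Frenkel, Langlands and Ng\^o \cite{FLN}
proposed to apply Poisson summation on the space of characteristic
polynomials, and identified the zero frequency, which should dominate, with the
trace of the trivial representation. See also Arthur \cite{A2}. The difficulty
is that the weights $\rho(P)$ are irregular. They involve a value of an Artin
$L$-function at $s=1$ and orbital integrals at all primes.

Altu\u{g} \cite{Al1,Al2} carried out the Poisson summation for $\GL_2$ over
$\Q$ and bounded the remaining terms with a power saving. There are extensions
to number fields \cite{EEKW} and to ramified test functions \cite{Ch}, and Deng
and Espinosa \cite{DE} have taken up $\GL_3$. Two archimedean variants are also
close to our subject. Matz \cite{Mz} showed, for $n\le3$, that the regular
elliptic elements give the main term of an analogous sum on
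$\mathfrak{gl}_n$. Dang and Li \cite{DL} counted periodic tori for cocompact
lattices and for $\SL_n(\Z)$. We know of no earlier proof, for a general group
and a general test function, that the regular elliptic part is asymptotic to
the trace of the trivial representation.

Let $\bG$ be a connected semisimple group over $\Q$, let $G=\bG(\R)$, and let
$\Gamma\subset\bG(\Q)$ be an arithmetic subgroup. We call $\gamma\in G$
\emph{rational} if $\Ad\gamma$ is defined over $\Q$. A rational element is
\emph{elliptic} if it is regular semisimple and its connected centralizer is
anisotropic over $\Q$. A \emph{Hecke set} is a nonempty finite union $M$ of
double cosets $\Gamma\gamma\Gamma$ with $\gamma$ rational. Its degree is
$d(M)=|\Gamma\bs M|=|M/\Gamma|$. For $f\in C_c(G)$ define
\begin{equation}\label{eq:J}
J(M,f)=\sum_{[\gamma]}\vol(\Gamma_\gamma\bs G_\gamma)
\int_{G_\gamma\bs G}f(x^{-1}\gamma x)\,dx ,
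\end{equation}
where $[\gamma]$ runs over the $\Gamma$-conjugacy classes of elliptic elements
of $M$, and the subscript denotes a centralizer. The trace of the trivial
representation is $d(M)\int_Gf$.

For $\Gamma=\SL_n(\Z)$, consider the Hecke set
$M_m=m^{-1/n}\{A\in\Mat_n(\Z)\mid\det A=m\}$. Its degree $d_n(m)$ is the number
of subgroups of index $m$ in $\Z^n$. For $P\in\mathcal P_m$ put
$u_P=(a_im^{-i/n})_{1\le i<n}\in\R^{n-1}$.

\begin{prop}\label{1.1}
For each $\varphi\in C_c^\infty(\R^{n-1})$ there is a function
$f\in C_c^\infty(\SL_n(\R))$ such that $\int f=\int\varphi$ and
\[
J(M_m,f)=m^{(n-1)/2}\sum_{P\in\mathcal P_m}\rho(P)\varphi(u_P)
\qquad\text{for all } m .
\]
If $\supp\varphi$ avoids the discriminant locus, then $f$ can be taken with
support in the regular semisimple set.
\end{prop}

Our main result is Theorem~\ref{main}. It applies to all $\bG$, $\Gamma$ and
$M$, and it is uniform in the level. Combined with known bounds for Hecke
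operators, it gives the next two statements.

\begin{thm}\label{1.2}
Suppose that $\bG$ is simply connected and absolutely almost simple, that $G$
is not compact, and that $\Gamma$ is a congruence subgroup. There is $\eta>0$
such that, for every $f\in C_c^\infty(G)$ and every $M=\Gamma a\Gamma$ with
$a\in\bG(\Q)$,
\[
J(M,f)=d(M)\int_Gf+O_{\Gamma,f}\bigl(d(M)^{1-\eta}\bigr).
\]
\end{thm}

\begin{thm}\label{1.3}
Put $\sigma_2=25/64$ and $\sigma_n=1/2$ for $n\ge3$. For
$\varphi\in C_c^\infty(\R^{n-1})$ and $\eta<\sigma_n/(n^2+2)$,
\[
\frac1{m^{(n-1)/2}}\sum_{P\in\mathcal P_m}\rho(P)\varphi(u_P)
=\frac{d_n(m)}{m^{n-1}}\int_{\R^{n-1}}\varphi+O_{\varphi,\eta}(m^{-\eta}).
\]
If $m$ is squarefree, or if $\supp\varphi$ avoids the discriminant locus, then
this holds for every $\eta<\sigma_n$.
\end{thm}

The points $u_P$ lie in a lattice of covolume $m^{-(n-1)/2}$. So the mean value
of $\rho(P)$, with the constant term held fixed, is $d_n(m)/m^{n-1}$ in every
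signature.

These theorems settle the asymptotic form of the problem. They do not establish
the Poisson summation formula sought in \cite{FLN,A2}. Since the spectral gap
is an input, they also give no new bound towards the Ramanujan conjecture.

Counting closed orbits by equidistribution goes back to Margulis \cite{Ma}. The
truncation in Section~\ref{sec:4} is standard in the trace formula \cite{A1},
and the passage from an operator norm to a pointwise estimate follows Clozel,
Oh and Ullmo \cite{COU}. The main step is the removal of the non-elliptic
classes in Section~\ref{sec:5}. The centralizer of a regular non-elliptic
element contains a split torus. Translation by this torus carries the
contribution of the class into the cusp without changing it, and in the cusp
the whole kernel has small mass. Thus no weighted orbital integral has to be
estimated.

Section~\ref{sec:2} contains the proof of Proposition~\ref{1.1}. In
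Section~\ref{sec:3} we state the main theorem and derive its consequences. The
last two sections supply its proof.

\section{Class numbers and conjugacy classes}\label{sec:2}

In this section $G=\SL_n(\R)$ and $\Gamma=\SL_n(\Z)$. Let $G^\pm$ be the group
of real matrices of determinant $\pm1$, with the Haar measure extending that of
$G$. Then $\Gamma\bs G=\GL_n(\Z)\bs G^\pm$ as measure spaces. Let
$\chi:G\to\R^{n-1}$ send a matrix to the coefficients $(a_1,\dots,a_{n-1})$ of
its characteristic polynomial. We write $\disc(u)$ for the discriminant of the
polynomial with coefficients $(u,1)$.

\subsection{Orbital integrals}
Let $e\in G$ have distinct eigenvalues, and put $u=\chi(e)$ and
$A=\R[e]\simeq\R^{r_1}\times\mathbb C^{r_2}$. The centralizer of $e$ in $G^\pm$
is the group $A^1$ of elements of $A$ of norm $\pm1$. Give $A$ the Lebesgue
measure $dy$ attached to the trace form, which is $dx$ on $\R$ and
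$2\,dx\,dx'$ on $\mathbb C$. Define the Haar measure $d^1y$ on $A^1$ by
$dy/s=d^1y\,ds/s$, where $s=|\mathrm N(y)|$. Set
\[
O_u(f)=\int_{A^1\bs G^\pm}f(x^{-1}ex)\,dx,\qquad
\theta_f(u)=|\disc(u)|^{1/2}O_u(f).
\]
These depend only on $u$, and they are continuous where $\disc(u)\ne0$.

The Weyl discriminant of $e$ has absolute value $|\disc(u)|$. The map sending
$y\in A$ to the $n$ coefficients of its characteristic polynomial has Jacobian
$|\disc|^{1/2}$, and it is generically $|\Aut_\R(A)|$-to-one onto its image.
The group $\Aut_\R(A)$ is also the Weyl group of $A^1$ in $G^\pm$. Hence the
Weyl integration formula reads
\begin{equation}\label{eq:weyl}
\int_Gf=\int_{\R^{n-1}}\theta_f(u)\,du .
\end{equation}
Applying this to the functions $f\cdot(\psi\circ\chi)$, we see that $\theta_f$
is the density of the push-forward of $f\,dx$ under $\chi$.

\subsection{Ideal classes}
An element $m^{-1/n}B$ of $M_m$ is elliptic exactly when the characteristic
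polynomial $P$ of $B$ is irreducible. The matrix $B$ then makes $\Z^n$ a
lattice over $\Z[t]/(P)$. By the theorem of Latimer and MacDuffee \cite{LM},
this gives a bijection between the $\GL_n(\Z)$-conjugacy classes with
characteristic polynomial $P$ and the ideal classes $[\mathfrak a]$ in
\eqref{eq:rho}. The centralizer of $B$ in $\GL_n(\Z)$ is
$(\mathfrak a:\mathfrak a)^\times$. With our measures, its covolume in $A^1$ is
$2^{r_1}(2\pi)^{r_2}R(\mathfrak a)/w(\mathfrak a)$.

\begin{proof}[\bf Proof of Proposition~\ref{1.1}]
The sum \eqref{eq:J} is the unfolding of the integral over $\Gamma\bs G$ of
$\sum f(x^{-1}\gamma x)$, where $\gamma$ runs over the elliptic elements of
$M_m$. Unfold it with respect to $\GL_n(\Z)$ instead. Since
$\disc P=m^{n-1}\disc(u_P)$, we get
\[
J(M_m,f)=\sum_{P\in\mathcal P_m}2^{r_1}(2\pi)^{r_2}H(P)\,O_{u_P}(f)
=m^{(n-1)/2}\sum_{P\in\mathcal P_m}\rho(P)\theta_f(u_P).
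\]
It remains to solve $\theta_f=\varphi$. The companion matrices form a section
of $\chi$, so $\chi$ is a submersion near them. Choose a smooth $F\ge0$ with
compact support in the set where $\chi$ is a submersion, and positive at the
companion matrices above $\supp\varphi$. Then $\theta_F$ extends to a smooth
function on $\R^{n-1}$ that is positive on $\supp\varphi$. The function
$f=F\cdot((\varphi/\theta_F)\circ\chi)$ satisfies $\theta_f=\varphi$ and is
supported in $\chi^{-1}(\supp\varphi)$. Finally $\int f=\int\varphi$ by
\eqref{eq:weyl}.
\end{proof}

\section{The asymptotics of $J(M,f)$}\label{sec:3}

We return to an arbitrary connected semisimple $\Q$-group $\bG$, of dimension
$\ell$ and $\Q$-rank $r$, with real Lie algebra $\g$. Groups over number fields
are included by restriction of scalars. Fix a Haar measure on $G$ and an
arithmetic subgroup $\Gamma_0\subset\bG(\Q)$. Let $\Gamma\subset\Gamma_0$ be any
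subgroup of finite index $I$, and put $X=\Gamma\bs G$.

\subsection{Outline of the method}
Fix a Euclidean norm on $\g$, and a $\Gamma_0$-stable lattice
$\Lambda\subset\g_\Q$ with $[\Lambda,\Lambda]\subset\Lambda$. For a Hecke set
$M$ write $d=d(M)$. The \emph{denominator} $N=N(M)$ is the least positive
integer such that $N\Ad(\gamma)\Lambda\subset\Lambda$ for all $\gamma\in M$.
The Hecke operator
\[
(T_M\Phi)(x)=\sum_{\gamma\in\Gamma\bs M}\Phi(\gamma x)
\]
multiplies constants by $d$ and preserves the space $L^2_0(X)$ of functions of
mean zero. Let $\nu=\nu(M)$ be its norm on $L^2_0(X)$. We have
\begin{equation}\label{eq:easy}
\nu\ge d^{1/2},\qquad d\ll IN^{\ell^3}.
\end{equation}
For the first inequality, take $\Phi$ of mean zero supported in a very small
ball. Then $T_M\Phi$ consists of $d$ copies of $\Phi$ with disjoint supports.
For the second, $N\Ad(\gamma)\Lambda$ has index $N^\ell$ in $\Lambda$, and
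there are at most $N^{\ell^3}$ such sublattices. Each arises from $O(I)$ cosets
$\gamma\Gamma$, because the stabilizer of $\Lambda$ in $G$ is discrete and so
contains $\Gamma_0$ with finite index.

For $f\in C_c(G)$ and $x\in X$ put
\begin{equation}\label{eq:K}
K_f(x)=\sum_{\gamma\in M}f(x^{-1}\gamma x)
=K_f^{\rm ell}(x)+K_f^{\rm ne}(x)+K_f^{\rm sing}(x).
\end{equation}
The three terms collect the elliptic elements, the remaining regular semisimple
elements, and the \emph{singular} elements, meaning those that are not regular
semisimple. Thus $J(M,f)=\int_XK_f^{\rm ell}$. Define
\[
\hgt(x)=\max_{0\ne v\in\Lambda}\|\Ad(x)^{-1}v\|^{-1},\qquad
X_T=\{x\in X\mid\hgt(x)\le T\}.
\]
With $T$ a fixed power of $2N$, the proof has three steps:
\begin{enumerate}
\item show that $K_f^{\rm ell}$ vanishes outside $X_T$, and that $K_f$ is
close to a constant in $L^1(X_T)$;
\item bound the mass of $K_f^{\rm ne}$ on $X_T$ by the mass of the full kernel
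on a shell $X_{T^B}\smallsetminus X_T$;
\item bound $K_f^{\rm sing}$ by the kernel of a function concentrated near the
singular set.
\end{enumerate}

\subsection{The main estimate and its consequences}
Let $k$ be the least even integer greater than $\ell$, and put
$\delta=1/(k+1)$. We write $\|f\|_k$ for the $C^k$-norm.

\begin{thm}\label{main}
Let $\Omega\subset G$ be compact, and let $f\in C^k(G)$ be supported in
$\Omega$. For a Hecke set $M$ put $E=I\,\nu\,(\log2N)^r$. Then
\begin{equation}\label{eq:main}
\int_X\Bigl|K_f^{\rm ell}(x)-\frac{d}{\vol X}\int_Gf\Bigr|\,dx
\ \ll\ \|f\|_k\bigl(E+d^{1-\delta}E^\delta\bigr).
\end{equation}
In particular, $J(M,f)-d\int_Gf$ satisfies the same bound. The term
$d^{1-\delta}E^\delta$ may be omitted if no singular element of $M$ is conjugate
in $G$ to an element of $\supp f$. The implied constant depends on $\Omega$ and
the data fixed above, but not on $\Gamma$, $M$ or $f$.
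\end{thm}

The function $K_f^{\rm ell}$ is a superposition of compact torus orbits. So
\eqref{eq:main} also says that these orbits equidistribute on average, with no
escape of mass, whenever $E/d\to0$.

\begin{proof}[\bf Proof of Theorem~\ref{1.2}]
Under the stated hypotheses there is $\eta_0>0$ such that
$\nu\ll dN^{-\eta_0}$ for all $M=\Gamma a\Gamma$. This is
\cite[Theorem~1.1]{COU}, together with the bound in \cite[\S3]{GMO} for the
decay function there by a negative power of the height. Take $\Gamma_0=\Gamma$.
Then $E\ll dN^{-\eta_0/2}$, so the error in Theorem~\ref{main} is
$O(dN^{-\delta\eta_0/2})$. Finally $N\gg d^{1/\ell^3}$ by \eqref{eq:easy}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{1.3}]
Take $\Lambda=\mathfrak{sl}_n(\Z)$, so that $N(M_m)$ divides $m$. The set $M_m$
is the union of $O(m^\epsilon)$ double cosets $M(b)$, indexed by the elementary
divisors $b_n\mid\dots\mid b_1$ with product $m$. We use the known bounds
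\[
d(M(b))\ll m^\epsilon\prod_{i<j}\frac{b_i}{b_j},\qquad
\nu(M(b))\ll d(M(b))\,(b_1/b_n)^{-\sigma_n+\epsilon}.
\]
The first is the usual count of sublattices of a given type. The second is in
\cite{COU} for $n\ge3$, and follows from the Kim--Sarnak bound \cite{KS} for
$n=2$. Now
\[
\prod_{i<j}\frac{b_i}{b_j}=m^{n-1}\prod_{i\ge2}b_i^{-2(i-1)},\qquad
\frac{b_n}{b_1}=\frac{b_n}{m}\prod_{i\ge2}b_i .
\]
Since $\sigma_n\le1/2$, it follows that
$\nu(M_m)\ll m^{n-1-\sigma_n+\epsilon}$ and $d_n(m)\ll m^{n-1+\epsilon}$. Here
$\ell=n^2-1$, so $\delta\ge1/(n^2+2)$. Apply Theorem~\ref{main} to the function
$f$ of Proposition~\ref{1.1} and divide by $m^{n-1}$. This proves everything
except the assertion for squarefree $m$.

Suppose that $m$ is squarefree and that $m^{-1/n}B\in M_m$ is singular. The
characteristic polynomial of $B$ is divisible by $Q^2$ for a nonconstant monic
$Q\in\Z[t]$. Then $Q(0)^2$ divides $m$, so $B$ has an eigenvalue of absolute
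value at most $1$. If $m^{-1/n}B$ is conjugate into $\supp f$, then all
eigenvalues of $B$ have absolute value $\gg m^{1/n}$. Hence $m$ is bounded, and
for all larger $m$ the sharper form of Theorem~\ref{main} applies.
\end{proof}

When the centralizers are compact, no regulators occur and we can count the
classes themselves.

\begin{cor}\label{count}
Suppose that $G$ is connected and has a compact Cartan subgroup $C$. Let $W$ be
the absolute Weyl group and $W_\R=N_G(C)/C$. Along any sequence of pairs
$(\Gamma,M)$ with $E/d\to0$,
\[
\sum_{[\gamma]}\frac1{|\Gamma_\gamma|}\ \sim\ \frac{|W|}{|W_\R|}\,d(M),
\]
where $[\gamma]$ runs over the $\Gamma$-conjugacy classes of regular semisimple
elements of $M$ that are conjugate in $G$ to an element of $C$.
\end{cor}

\begin{proof}
These classes are elliptic, and each contributes
$|\Gamma_\gamma|^{-1}\int_Gf(x^{-1}\gamma x)\,dx$ to $J(M,f)$. Let $D$ be the
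Weyl discriminant, and let $G'$ be the open set of regular elements conjugate
into $C$. Choose $F\ge0$ in $C_c^\infty(G)$ with $F(x^{-1}cx)\ge1$ for all
$c\in C$ and all $x$ in some compact set of volume $1$. Then
$F^\natural(y)=\int_GF(x^{-1}yx)\,dx$ is smooth and at least $1$ on $G'$.

Let $\psi:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in
$[-2,2]$. For $\epsilon>0$ put $\psi_\epsilon=\psi(D/\epsilon)$. Apply
Theorem~\ref{main} to $(1-\psi_\epsilon)F/F^\natural$, extended by zero outside
$G'$. By the Weyl integration formula, with $\vol C=1$,
\[
\frac1d\sum_{[\gamma]}\frac{1-\psi_\epsilon(\gamma)}{|\Gamma_\gamma|}
\longrightarrow\frac1{|W_\R|}\int_C(1-\psi_\epsilon)|D| .
\]
The omitted part is at most $J(M,\psi_\epsilon F)/d$, which tends to
$\int_G\psi_\epsilon F$. Now let $\epsilon\to0$ and use $\int_C|D|=|W|$.
\end{proof}

For $\SL_2(\Z)$ and $M_m$, the right side is $2\sum_{e\mid m}e$, which is the
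main term of the Kronecker--Hurwitz relation.

\section{Estimates for the truncated kernel}\label{sec:4}

From now on, implied constants have the dependence stated in
Theorem~\ref{main}.

\subsection{Reduction theory}
Let $\bP$ be a minimal parabolic $\Q$-subgroup. Let $A$ be the identity
component of the real points of a maximal split torus of $\bP$, and let
$\alpha_1,\dots,\alpha_r$ be the simple roots. Put
\[
A_t=\{a\in A\mid\alpha_i(a)\ge t\text{ for all }i\},\qquad
|a|=\max(1,\alpha_1(a),\dots,\alpha_r(a)).
\]
By reduction theory \cite[\S\S12--15]{Bo}, we have
$G=\Gamma_0\,\Xi\,\omega A_tK$ for a finite set $\Xi\subset\bG(\Q)$ and a
Siegel set $\omega A_tK$. Moreover, the union of the sets $a^{-1}\omega a$ with
$a\in A_t$ is relatively compact. Thus every point of $\Gamma_0\bs G$ has a
representative
\begin{equation}\label{eq:rep}
x=\xi ag,\qquad \xi\in\Xi,\quad a\in A_t,\quad g\in\mathcal C,
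\end{equation}
where $\mathcal C$ is a fixed compact set. The lattice $\Ad(\xi)^{-1}\Lambda$ is
commensurable with a direct sum of lattices in the weight spaces $\g_\beta$ of
$A$. Hence $\hgt(x)\asymp\max_\beta\beta(a)$, and for a constant $h$ we have
\begin{equation}\label{eq:ht}
|a|\ll\hgt(x)\ll|a|^h .
\end{equation}
For a compact set $\Omega$ put
$m_\Omega(x)=|\{\gamma\in\Gamma_0\mid x^{-1}\gamma x\in\Omega\}|$.

\begin{lem}\label{red}
There is $c>0$ such that the following hold for $T\ge2$.
\begin{enumerate}
\item $\vol(X\smallsetminus X_T)\ll T^{-c}\vol X$.
\item $\int_{X_T}m_\Omega(x)\,dx\ll I(\log T)^r$.
\item If $\gamma\in M$ is elliptic and $x^{-1}\gamma x\in\Omega$, then
$\hgt(x)\ll N^h$.
\end{enumerate}
\end{lem}

\begin{proof}
The functions $\hgt$ and $m_\Omega$ are $\Gamma_0$-invariant, so in (1) and (2)
we may assume $\Gamma=\Gamma_0$.

(1) On the Siegel set, the Haar measure has density
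$\prod_i\alpha_i(a)^{-e_i}$ in the variable $a$, with all $e_i>0$. The claim
follows from \eqref{eq:ht}.

(2) The set of $a\in A_t$ with $|a|\ll T$ is covered by $O((\log T)^r)$
translates of a fixed compact subset of $A$. So $X_T$ is covered by the images
of $O((\log T)^r)$ sets $x_0\mathcal C'$, with $\mathcal C'$ compact and fixed.
If $x\in x_0\mathcal C'$ and $x^{-1}\gamma x\in\Omega$, then
$\gamma x\in x_0\mathcal C'\Omega$. On the image of $x_0\mathcal C'$ we
therefore have
\[
m_\Omega(x)\le\sum_{\gamma\in\Gamma_0}\mathbf 1_{x_0\mathcal C'\Omega}(\gamma x).
\]
The integral of the right side over $X$ is $\vol(\mathcal C'\Omega)$, which does
not depend on $x_0$.

(3) Conjugation by $\Gamma_0$ preserves ellipticity and the condition
$N\Ad(\gamma)\Lambda\subset\Lambda$. So we may assume that $x$ has the form
\eqref{eq:rep}. Put $\gamma'=\xi^{-1}\gamma\xi$. In a rational basis adapted to
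the weight spaces, the entries of $\Ad\gamma'$ are rational numbers with
denominators $O(N)$. Since $a^{-1}\gamma'a$ is bounded, the entries of the block
$\g_\beta\to\g_{\beta'}$ are $O(\beta'(a)/\beta(a))$.

Let $\bP_i\supset\bP$ be the maximal parabolic subgroup attached to $\alpha_i$.
If $\g_\beta\subset\operatorname{Lie}\bP$ and
$\g_{\beta'}\not\subset\operatorname{Lie}\bP_i$, then
$\beta(a)/\beta'(a)\gg\alpha_i(a)$. Suppose that $\alpha_i(a)$ exceeds a
sufficiently large multiple of $N$. Then all these blocks vanish, and so
$\bP\subset\gamma'^{-1}\bP_i\gamma'$. Conjugate parabolic subgroups containing
$\bP$ are equal. Hence $\gamma'\in\bP_i(\R)$.

The image of $\gamma'$ in the adjoint group is then a semisimple rational point
of a proper parabolic $\Q$-subgroup. It lies in a Levi subgroup defined over
$\Q$, and so it centralizes a nontrivial split torus. This contradicts
ellipticity. Thus $|a|\ll N$, and \eqref{eq:ht} gives the claim.
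\end{proof}

\subsection{The full kernel}
Write $\kappa(f)=d\int_Gf/\vol X$.

\begin{prop}\label{full}
If $f\in C^k(G)$ is supported in $\Omega$ and $T\ge2$, then
\[
\int_{X_T}|K_f(x)-\kappa(f)|\,dx\ll\|f\|_k\,I\nu(\log T)^r .
\]
\end{prop}

\begin{proof}
First let $f=\phi*\psi$, where $\phi$ and $\psi$ are continuous and supported
in a fixed symmetric compact set $\Omega_1$. For $x\in G$ define functions on
$X$ by
\[
\Phi_x(y)=\sum_{\gamma\in\Gamma}\phi(x^{-1}\gamma y),\qquad
\Psi_x(y)=\sum_{\gamma\in\Gamma}\psi(y^{-1}\gamma^{-1}x).
\]
Then
\[
K_f(x)=\int_G\sum_{\gamma\in M}\phi(x^{-1}\gamma y)\,\psi(y^{-1}x)\,dy
=\int_X(T_M\Phi_x)\,\Psi_x .
\]
The integrals of $\Phi_x$ and $\Psi_x$ over $X$ are $\int_G\phi$ and
$\int_G\psi$. Separating the constant functions gives
\[
|K_f(x)-\kappa(f)|\le\nu\,\|\Phi_x\|_2\|\Psi_x\|_2 .
\]
Put $\Omega_2=\Omega_1\Omega_1$. If $x^{-1}\gamma y$ and $x^{-1}\gamma'y$ lie in
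$\Omega_1$, then $x^{-1}\gamma\gamma'^{-1}x\in\Omega_2$. So the sum defining
$\Phi_x(y)$ has at most $m_{\Omega_2}(x)$ nonzero terms, and
$\|\Phi_x\|_2^2\le m_{\Omega_2}(x)\|\phi\|_\infty\|\phi\|_{L^1}$. The same holds
for $\Psi_x$. Thus
\begin{equation}\label{eq:point}
|K_f(x)-\kappa(f)|\ll\nu\,m_{\Omega_2}(x)\,\|\phi\|_\infty\|\psi\|_\infty .
\end{equation}

For general $f$ we use the factorization of Duflo and Labesse; see
\cite[\S4]{A1}. Let $U$ be the $(k/2)$-th power of the sum of the squares of a
basis of $\g$, viewed as a distribution supported at the identity. Convolution
with $U$ is an elliptic operator of order $k>\ell$. It has a local fundamental
solution that is continuous, and smooth away from the identity. Cutting this
off, we write the Dirac measure as $U*\psi_1+\psi_2$ with
$\psi_1,\psi_2\in C_c(G)$. Hence
\[
f=(f*U)*\psi_1+f*\psi_2,\qquad\|f*U\|_\infty\ll\|f\|_k .
\]
Apply \eqref{eq:point} to both terms and integrate, using Lemma~\ref{red}(2).
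\end{proof}

\section{Estimates for the non-elliptic classes}\label{sec:5}

\subsection{The regular classes}
For a regular semisimple $\gamma\in M$, let $\bT_\gamma$ be its connected
centralizer. This is a maximal torus defined over $\Q$, with Lie algebra
$\ker(\Ad\gamma-1)$.

\begin{lem}\label{push}
There is a constant $B>1$ with the following property. Let $T\ge2N$, and let
$\gamma\in M$ be regular semisimple but not elliptic. Then there is
$z\in\bT_\gamma(\R)$ such that, for all $x\in G$,
\[
x^{-1}\gamma x\in\Omega\ \text{ and }\ \hgt(x)\le T
\quad\Longrightarrow\quad T<\hgt(zx)\le T^B .
\]
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of roots of $\bT_\gamma$ over $\overline\Q$. The Galois
group acts on the cocharacters through a subgroup $H$ of the finite group
$\Aut(\Sigma)$. Since $\bT_\gamma$ is isotropic, $H$ has a nonzero fixed vector.
Hence $\mu=\sum_{\tau\in H}\tau(\alpha^\vee)$ is nonzero for some coroot
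$\alpha^\vee$. This cocharacter is defined over $\Q$, and its weights on $\g$
are at most $3|\Aut(\Sigma)|$ in absolute value. Write
\[
\Ad\mu(s)=\sum_js^j\pi_j ,
\]
where the projections $\pi_j$ are defined over $\Q$. Some $\pi_j$ with $j>0$ is
nonzero. We shall take $z=\mu(s)$ with $s$ a fixed power of $T$.

Let $x$ satisfy the hypotheses. Call a quantity \emph{moderate} if its absolute
value is at most $T^{O(1)}$, with an exponent independent of $x$, $\gamma$, $M$
and $T$. The lattice $\Ad(x)^{-1}\Lambda$ has fixed covolume, and its minimum is
at least $1/T$. By Minkowski's second theorem, $\Lambda$ has a basis
$v_1,\dots,v_\ell$ such that the vectors $\Ad(x)^{-1}v_i$ have moderate length.
By Cramer's rule, so do the vectors of the basis dual to them. Thus an
endomorphism $L$ of $\g$ has a moderate matrix in the basis $(v_i)$ if and only
if $\Ad(x)^{-1}L\Ad(x)$ has moderate norm. All matrices below refer to the
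basis $(v_i)$.

The matrix of $N\Ad\gamma$ is integral and moderate. By Cramer's rule again,
$\ker(\Ad\gamma-1)$ has a basis consisting of elements of $\Lambda$ with
moderate coordinates. Some integer combination $Y$ of these, with bounded
coefficients, has the property that the numbers $\beta(Y)$ for
$\beta\in\Sigma\cup\{0\}$ are pairwise distinct. Indeed, only a bounded number
of hyperplanes must be avoided.

The matrix of $\ad Y$ is integral and moderate. Its eigenvalues $\beta(Y)$ are
therefore moderate algebraic integers, and they are permuted by the Galois
group. So
\[
\Delta=\prod_{\beta\ne\beta'}\bigl(\beta(Y)-\beta'(Y)\bigr)
\]
is a nonzero moderate rational integer. Here and in the next formula, $\beta$
and $\beta'$ range over $\Sigma\cup\{0\}$. We have
\[
\pi_j=\sum_{\langle\beta,\mu\rangle=j}\ \prod_{\beta'\ne\beta}
\frac{\ad Y-\beta'(Y)}{\beta(Y)-\beta'(Y)} .
\]
The entries of $\Delta\pi_j$ are thus moderate algebraic integers. They are also
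rational, so they lie in $\Z$.

Choose $j>0$ and $i$ with $v=\Delta\pi_jv_i\ne0$. Then $v\in\Lambda$, and
$\|\Ad(x)^{-1}v\|\le T^{B_1}$ for a constant $B_1$. Put $s=T^{B_1+2}$ and
$z=\mu(s)$. This element does not depend on $x$. We get
\[
\|\Ad(zx)^{-1}v\|=s^{-j}\|\Ad(x)^{-1}v\|\le T^{-2},
\]
so $\hgt(zx)>T$. On the other hand, $\Ad z=\sum s^j\pi_j$ has a moderate
matrix. Hence $\hgt(zx)\le\|\Ad(x^{-1}zx)\|\hgt(x)$ is moderate.
\end{proof}

\begin{prop}\label{ne}
Let $F\ge0$ be continuous and supported in $\Omega$, and let $T\ge2N$. Then
\[
\int_{X_T}K_F^{\rm ne}\le\int_{X_{T^B}\smallsetminus X_T}K_F .
\]
\end{prop}

\begin{proof}
Let $\gamma\in M$ be regular semisimple and not elliptic. The group
$\Gamma'=\Gamma\cap\bT_\gamma(\R)$ has finite index in $\Gamma_\gamma$. For a
measurable set $Z\subset X$, the conjugacy class of $\gamma$ contributes
\[
\frac1{[\Gamma_\gamma:\Gamma']}\int_{\Gamma'\bs G}
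F(x^{-1}\gamma x)\,\mathbf 1_Z(\Gamma x)\,dx
\]
to $\int_ZK_F$. The element $z$ of Lemma~\ref{push} commutes with $\Gamma'$ and
with $\gamma$. So $x\mapsto zx$ is a measure preserving bijection of
$\Gamma'\bs G$ that leaves $F(x^{-1}\gamma x)$ unchanged. By the lemma, the
contribution for $Z=X_T$ is at most the contribution for
$Z=X_{T^B}\smallsetminus X_T$. Sum over the classes, and use the fact that all
terms of $K_F$ are nonnegative.
\end{proof}

\subsection{The singular classes}

\begin{prop}\label{sing}
Let $f$ be continuous and supported in $\Omega$. For $T\ge2$ and
$0<\epsilon\le1$,
\[
\int_{X_T}|K_f^{\rm sing}|\ll
\|f\|_\infty\bigl(d\epsilon+\epsilon^{-k}I\nu(\log T)^r\bigr).
\]
\end{prop}

\begin{proof}
The singular elements of $G$ form the zero set of the Weyl discriminant. This
is a real algebraic set of dimension less than $\ell$. Let $S$ be its
intersection with $\Omega$. By the bound for the volume of a tube around a real
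algebraic set \cite{Wo}, a maximal $\epsilon$-separated subset of $S$ has
$O(\epsilon^{1-\ell})$ elements. Add up bump functions of radius $2\epsilon$
centred at these points. This gives a smooth $F_\epsilon\ge0$, supported in a
fixed compact set, with
\[
F_\epsilon\ge1\text{ on }S,\qquad\int_GF_\epsilon\ll\epsilon,\qquad
\|F_\epsilon\|_k\ll\epsilon^{-k}.
\]
Then $|K_f^{\rm sing}|\le\|f\|_\infty K_{F_\epsilon}$, and
Proposition~\ref{full} gives the result.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{main}]
We may assume $\|f\|_k=1$. Fix a smooth compactly supported $F\ge0$ with
$F\ge1$ on $\Omega$, and apply the preceding results with $\supp F$ in place of
$\Omega$. Let $T=(2N)^{B_0}$, where $B_0$ is a large constant. By
Lemma~\ref{red}(3), $K_f^{\rm ell}$ vanishes outside $X_T$. By
Lemma~\ref{red}(1) and \eqref{eq:easy},
\begin{equation}\label{eq:tail}
d\,\frac{\vol(X\smallsetminus X_T)}{\vol X}\ll dT^{-c}\ll I\ll E .
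\end{equation}
In view of \eqref{eq:K}, the left side of \eqref{eq:main} is at most
\[
|\kappa(f)|\vol(X\smallsetminus X_T)+\int_{X_T}|K_f-\kappa(f)|
+\int_{X_T}K_F^{\rm ne}+\int_{X_T}|K_f^{\rm sing}| .
\]
The first term is $O(E)$ by \eqref{eq:tail}, and the second is $O(E)$ by
Proposition~\ref{full}. By Proposition~\ref{ne}, the third is at most
\[
\kappa(F)\vol(X\smallsetminus X_T)+\int_{X_{T^B}}|K_F-\kappa(F)| .
\]
This is $O(E)$ for the same two reasons, since $\log T^B\ll\log2N$.

The fourth term vanishes if no singular element of $M$ is conjugate into
$\supp f$. In general it is $O(d\epsilon+\epsilon^{-k}E)$ by
Proposition~\ref{sing}. Taking $\epsilon=\min(1,(E/d)^\delta)$ makes it
$O(E+d^{1-\delta}E^\delta)$.
\end{proof}

\end{document}
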